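\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On the Kazdan--Warner problem for complete metrics on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Kazdan--Warner theorem to complete metrics on arbitrary open manifolds of dimension at least three. Whether a smooth function is the scalar curvature of a complete metric depends only on its signs: one sign for the whole manifold and one at each end. No assumption is made on the topology of the ends or on the growth of the function. In particular, if a manifold carries a complete metric of uniformly positive scalar curvature, then every smooth function on it is the scalar curvature of a complete metric. The proof uses infinitely many compactly supported deformations, controlled by the Dirichlet spectra of Schr\"odinger operators.
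\end{abstract}

\maketitle

\section{Introduction}

A basic theorem on scalar curvature is the \emph{trichotomy} of Kazdan and Warner (\cite{K-W2, K-W3, K-W4}). On a closed connected manifold of dimension $n\geq 3$, the set of scalar curvature functions is one of three sets: all smooth functions; the zero function together with the functions that are negative somewhere; or the functions that are negative somewhere. Thus the sign of a function is the only thing that matters.

On an open manifold the natural problem is to prescribe the scalar curvature of a \emph{complete} metric. It goes back to the same series of papers (see also \cite{Kazdan2}). Kazdan and Warner solved it for the plane: a smooth function $K$ on $\mathbb{R}^2$ is the curvature of a complete metric if and only if $\liminf_{|x|\to\infty}K(x)\leq 0$ (\cite{K-W1}). In higher dimensions they showed that every function is a scalar curvature on a noncompact open submanifold of a closed manifold, but their metrics need not be complete (\cite{K-W2}).

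For complete metrics with $n\geq3$ there are many partial results. Bland and Kalka proved that every open manifold has a complete metric of constant negative scalar curvature (\cite{B-K}). Schoen constructed complete metrics of constant positive scalar curvature on punctured spheres (\cite{Schoen}). The problem was studied in a fixed conformal class by Ni (\cite{Ni}) and by Aviles and McOwen (\cite{A-M}), and on warped product ends by Leung (\cite{Leung}). These works restrict the function, or the geometry at infinity, or both. In a fixed conformal class some restriction is needed even for constant functions, by an example of Jin (\cite{Jin}).

More is known if one asks only for a lower bound. Gromov and Lawson found obstructions which distinguish positive from uniformly positive scalar curvature (\cite{G-L}). Recently Chen (\cite{Chen}) and Wang and Zhu (\cite{W-Z1, W-Z2}) showed that sufficiently slow quadratic decay can be improved to uniform positivity, as conjectured by Gromov (\cite[Section 3.6.1]{Gromov2}); see also \cite{Das}. To our knowledge, however, no analogue of the trichotomy was available for open manifolds. The purpose of this article is to prove one.

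Our approach comes from the theory of compactly supported deformations. Corvino showed that small changes of scalar curvature can be realized locally on non-static domains (\cite{Corvino}), and Lohkamp showed that any decrease can be realized locally up to a small error (\cite{Lohkamp}). Yuan found that compactly supported \emph{conformal} deformations are governed by the first Dirichlet eigenvalue of
$$\mathscr{L}_g=-\Delta_g-\frac{R_g}{n-1}$$
(\cite{Yuan}). A positive eigenvalue gives a comparison principle. A negative one gives a deformation, built from the eigenfunction and a boundary layer $e^{-1/\phi}$ adapted from \cite{B-M-N}. We use this last construction in Lemma \ref{lem:spread}, for a related operator, on larger and larger domains of an open manifold. An operator of the same form as $\mathscr{L}_g$ appears as a linearization in the proof of Theorem \ref{thm:exact}.

Throughout, $M$ is a connected noncompact smooth manifold without boundary, of dimension $n\geq3$. It need not be orientable or of finite topological type. Fix an exhaustion of $M$ by compact smooth domains $A_1, A_2,\dots$, each contained in the interior of the next, and put $A_0=\emptyset$. An \emph{end} $e$ is a decreasing sequence $U_k(e)$ of components of $M\setminus A_k$. A property holds \emph{near $e$} if it holds on some $U_k(e)$, and $\liminf_eK=\lim_{k\to\infty}\inf_{U_k(e)}K$. Every divergent sequence in $M$ has a subsequence converging to an end.

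\begin{definition}
The \emph{sign profile} $s_K$ of a function $K\in C^\infty(M)$ consists of the number
$$
s_K(M)=\begin{cases}
-1&\text{if $K$ is negative somewhere},\\
0&\text{if $K\equiv0$},\\
1&\text{if $K\geq0$ and $K\not\equiv0$},
\end{cases}
$$
and, for each end $e$, the number
$$
s_K(e)=\begin{cases}
-1&\text{if $K$ is negative somewhere in every $U_k(e)$},\\
0&\text{if $K\geq0$ near $e$ and $\liminf_eK=0$},\\
1&\text{if $\liminf_eK>0$}.
\end{cases}
$$
We write $s_K\leq s_{K'}$ if the inequality holds at $M$ and at every end.
\end{definition}

The profile does not depend on the exhaustion. Our main result is the following.

\begin{theorem}\label{thm:main}
A function $K\in C^\infty(M)$ is the scalar curvature of a complete metric on $M$ if and only if $M$ carries a complete metric $g$ with
$$s_K\leq s_{R_g}.$$
In particular, if two functions have the same sign profile, then either both are scalar curvatures of complete metrics or neither is.
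\end{theorem}

\begin{remark}
Like the trichotomy, Theorem \ref{thm:main} reduces the prescription problem to the existence of metrics satisfying sign conditions. It does not decide which manifolds carry such metrics. If $M$ has one end, there are only six profiles, and the set of scalar curvatures of complete metrics is one of at most eight explicit sets.
\end{remark}

Three special cases deserve a separate statement.

\begin{corollary}\label{cor:three}
Call $K\in C^\infty(M)$ \emph{realizable} if it is the scalar curvature of a complete metric.

$(I)$: Every function with $s_K(e)=-1$ at all ends is realizable.

$(II)$: $M$ carries a complete metric of positive scalar curvature if and only if every function with $\liminf_eK\leq0$ at all ends is realizable. In this case $M$ carries a complete scalar-flat metric.

$(III)$: $M$ carries a complete metric of uniformly positive scalar curvature if and only if every smooth function is realizable. In this case $M$ carries a complete metric of constant positive scalar curvature.
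\end{corollary}

Part $(I)$ contains the theorem of Bland and Kalka. Together with known obstructions, Theorem \ref{thm:main} also gives explicit answers on standard manifolds. The second one below has the same form as the theorem of Kazdan and Warner for the plane.

\begin{corollary}\label{cor:examples}
Let $n\geq3$.

$(I)$: On $\mathbb{R}^n$ every smooth function is realizable.

$(II)$: On $T^{n-2}\times\mathbb{R}^2$, a smooth function $K$ is realizable if and only if $\liminf_{x\to\infty}K(x)\leq0$.

$(III)$: On $T^{n-1}\times\mathbb{R}$, a smooth function $K$ is realizable if and only if $\liminf_eK\leq0$ at both ends and $K$ is either identically zero or negative somewhere.
\end{corollary}

One step of the proof removes the error term from Lohkamp's theorem on open manifolds.

\begin{theorem}\label{thm:exact}
Let $g$ be a metric on $M$ and let $K<R_g$ be a smooth function. For every $\varepsilon>0$ there is a smooth metric $\hat g$ with
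$$R_{\hat g}=K\quad\text{and}\quad e^{-\varepsilon}g\leq\hat g\leq e^{\varepsilon}g.$$
\end{theorem}

Another step makes the scalar curvature tend to infinity along a uniformly positive end, without losing completeness (Proposition \ref{prop:growth}). For this we use the capillary regularization of Schoen and Yau (\cite{S-Y}), with the tangent profile familiar from Gromov's $\mu$-bubbles (\cite{Gromov2}). Graphs followed by conformal changes are also used by Wang and Zhang (\cite{W-Zh}). The idea of rescaling compact blocks and joining them by long necks appears in the work of Wang and Zhu (\cite{W-Z2}), and we claim no novelty for it. We give a self-contained construction, because we need one that is supported in a given end and works in every dimension.

In Section 2 we prove Theorem \ref{thm:exact} and a criterion for realizability. In Section 3 we deform a metric along its ends until this criterion applies, and we deduce Theorem \ref{thm:main} and its corollaries.

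\section{Compactly supported deformations and prescribed scalar curvature}

In this section we show that a function is realizable once it can be rearranged to lie below the scalar curvature of a complete metric. Put
$$a=\frac{4(n-1)}{n-2},\qquad p=\frac{n+2}{n-2},$$
and fix an exponent $q>n$. The scalar curvature of $u^{\frac4{n-2}}g$ is
\begin{equation}\label{eq:conf}
u^{-p}\left(-a\Delta_gu+R_gu\right).
\end{equation}
We will use the following result.

\begin{theorem}[Lohkamp {\cite[Theorem 1]{Lohkamp}}]\label{thm:lohkamp}
Let $(M^n,g)$ be a Riemannian manifold with $n\geq3$, and let $U$ be a relatively compact open set. Let $K'$ be a smooth function with $K'<R_g$ on $U$ and $K'=R_g$ outside $U$. For every $\delta>0$ there is a smooth metric $g'$, arbitrarily close to $g$ in $C^0$, which equals $g$ outside the $\delta$-neighborhood of $U$ and satisfies $|R_{g'}-K'|\leq\delta$.
\end{theorem}

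\begin{proof}[Proof of Theorem \ref{thm:exact}]
We construct metrics $g_0=g,g_1,g_2,\dots$ with the following properties:
\begin{itemize}
\item[(a)] $R_{g_j}\geq K$ on $M$ with equality on $A_j$, and $g_j=g$ outside a compact set;
\item[(b)] $e^{-\varepsilon2^{-j-1}}g_j\leq g_{j+1}\leq e^{\varepsilon2^{-j-1}}g_j$;
\item[(c)] $\|g_{j+1}-g_j\|_{C^j(A_{j-1},g)}\leq2^{-j}$ for $j\geq2$.
\end{itemize}
Their limit is then the required metric.

Suppose $g_j$ is given. Choose a compactly supported smooth function $0\leq\xi\leq1$ with $\xi=1$ on $A_{j+1}$, and put
$$K'=\xi K+(1-\xi)R_{g_j}.$$
Then $K\leq K'\leq R_{g_j}$, and $K'=K$ on $A_{j+1}$. The set $U=\{K'<R_{g_j}\}$ is contained in $\supp\xi\setminus A_j$.

Let $\Omega$ be a connected relatively compact smooth domain containing the compact set $Z=\supp\xi\cup\supp(g_j-g)$. We may assume that $0$ is not a Dirichlet eigenvalue of
$$\mathscr{L}=-\Delta_{g_j}-\frac{K'}{n-1}$$
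on $\Omega$. Indeed, by unique continuation each eigenvalue decreases strictly along the family of small tubular enlargements of $\Omega$, so only countably many members of the family are excluded. Thus $\mathscr{L}:W_0^{1,q}(\Omega)\to W^{-1,q}(\Omega)$ is an isomorphism. Fix an open collar $\mathcal{C}\subset\Omega$ of $\partial\Omega$ whose closure misses $Z$. On $\mathcal{C}$ we have $g_j=g$ and $K'=R_g>K$.

Theorem \ref{thm:lohkamp} gives metrics $\gamma_k$ with $\gamma_k\to g_j$ and $R_{\gamma_k}\to K'$ uniformly. For large $k$ they equal $g_j$ outside $\Omega$, on $\mathcal{C}$, and on a fixed neighborhood of $A_{j-1}$. Since $W^{1,q}\subset C^0$, we can define maps $F_k$ from a small ball of $W_0^{1,q}(\Omega)$ to $W^{-1,q}(\Omega)$ by
$$F_k(v)[\varphi]=\int_\Omega\Big(a\langle\nabla v,\nabla\varphi\rangle_{\gamma_k}+\big(R_{\gamma_k}(1+v)-K'(1+v)^p\big)\varphi\Big)\,dv_{\gamma_k}.$$
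This formula involves $\gamma_k$ and $R_{\gamma_k}$ but none of their derivatives. Hence $F_k$ converges in $C^1$, uniformly on the ball, to the map $F$ obtained by replacing $\gamma_k$ with $g_j$ and $R_{\gamma_k}$ with $K'$. As $p-1=a/(n-1)$, we have
$$F(0)=0,\qquad DF(0)=a\mathscr{L}.$$
By the inverse function theorem, for large $k$ there are $v_k\to0$ in $W_0^{1,q}(\Omega)$ with $F_k(v_k)=0$. They are smooth by elliptic regularity, and $(1+v_k)^{\frac4{n-2}}\gamma_k$ has scalar curvature $K'$ on $\Omega$. On $\mathcal{C}$ and near $A_{j-1}$ the equation does not depend on $k$, so there $v_k\to0$ smoothly on compact subsets.

Choose $\chi\in C_0^\infty(\Omega)$ with $0\leq\chi\leq1$ and $\chi=1$ near $\Omega\setminus\mathcal{C}$, and put
$$g_{j+1}=(1+\chi v_k)^{\frac4{n-2}}\gamma_k.$$
Its scalar curvature is $K'$ outside the compact subset $\supp\chi\cap\supp(1-\chi)$ of $\mathcal{C}$. On that subset it converges uniformly to $R_g>K$. So (a), (b) and (c) hold for large $k$.
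\end{proof}

The next proposition is a noncompact version of the rearrangement argument of Kazdan and Warner (\cite{K-W3, K-W4}). The rearranging diffeomorphism now has to be proper, and this is the reason the ends enter.

\begin{proposition}\label{prop:criterion}
Let $g$ be complete and let $K\in C^\infty(M)$. Suppose that

$(i)$: $R_g>\inf_MK$ on $M$;

$(ii)$: for every end $e$ and every $k$, we have $R_g>\inf_{U_k(e)}K$ near $e$.

\noindent Then $K$ is the scalar curvature of a complete metric.
\end{proposition}

\begin{proof}
Let $C_1,C_2,\dots$ be the open $n$-simplices of a smooth locally finite triangulation of $M$, and put $r_i=\min_{\overline C_i}R_g$. Call $k\geq0$ \emph{admissible for $i$} if $\overline C_i$ lies in a component $U$ of $M\setminus A_k$ with $\inf_UK<r_i$. By $(i)$, the value $0$ is always admissible.

A fixed $k$ is admissible for all but finitely many $i$. Otherwise, choose for each exceptional $i$ a point $y_i\in\overline C_i$ with $R_g(y_i)=r_i$. A subsequence converges to an end $e$. Along it we eventually have $\overline C_i\subset U_k(e)$, and so $R_g(y_i)\leq\inf_{U_k(e)}K$. This contradicts $(ii)$. Therefore the largest admissible value $k(i)$ tends to infinity with $i$.

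Choose an arc in $M\setminus A_{k(i)}$ from a point $z_i\in C_i$ to a point $x_i$ with $K(x_i)<r_i$. These arcs form a locally finite family. The conditions on them are open and $n\geq3$, so we may take them embedded and pairwise disjoint. Working in disjoint, locally finite neighborhoods of the arcs, we obtain a diffeomorphism $\Phi$ of $M$ with $\Phi(z_i)=x_i$ for all $i$. Put $K_1=K\circ\Phi$. There are numbers $\delta_i>0$ and balls $B_i\subset C_i$ about $z_i$ with $K_1\leq r_i-\delta_i$ on $B_i$.

Let $D_i\subset C_i$ be a slightly shrunken closed simplex, to be specified below. There is a compactly supported diffeomorphism of $C_i$ taking $D_i$ into $B_i$. Together these form a diffeomorphism $\Psi$ of $M$, and $K_2=K_1\circ\Psi$ satisfies
\begin{equation}\label{eq:K2}
K_2\leq R_g-\delta_i\ \text{ on }D_i,\qquad K_2\leq R_g-\delta_i+m_i\ \text{ on }\overline C_i.
\end{equation}
Here $m_i=\delta_i+\max_{\overline C_i}|K_1|+\max_{\overline C_i}|R_g|$ does not depend on $D_i$.

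Fix a locally finite family of relatively compact smooth domains $\Omega_i\supset\overline C_i$, and cutoffs $\chi_i\in C_0^\infty(\Omega_i)$ with $\chi_i\geq0$ and $\chi_i=1$ near $\overline C_i$. Choose smooth functions $0\leq b_i\leq2m_i$, supported in $\{\chi_i=1\}$, with $b_i=2m_i$ on $\overline C_i\setminus D_i$. By taking $D_i$ large we can make $\|b_i\|_{L^q}$ as small as we wish. Solve
$$-a\Delta_gv_i=b_i\ \text{ in }\Omega_i,\qquad v_i=0\ \text{ on }\partial\Omega_i.$$
Then $v_i\geq0$, and $\|v_i\|_{C^1}$ is bounded by $\|b_i\|_{L^q}$ times a constant depending only on $\Omega_i$. Hence $\chi_iv_i$ and $a\Delta_g(\chi_iv_i)+b_i$ are as small as we wish in $C^0$, independently for each $i$.

Put $u=1+\sum_i\chi_iv_i$ and $\tilde g=u^{\frac4{n-2}}g$. By \eqref{eq:conf} and local finiteness, we can arrange that
$$R_{\tilde g}>R_g-\delta_i+\tfrac12b_i\quad\text{on }\overline C_i$$
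for every $i$. By \eqref{eq:K2}, $R_{\tilde g}>K_2$ on $M$. Since $u\geq1$, the metric $\tilde g$ is complete. Theorem \ref{thm:exact} now gives a complete metric with scalar curvature $K_2=K\circ\Phi\circ\Psi$. Its pullback by $(\Phi\circ\Psi)^{-1}$ has scalar curvature $K$.
\end{proof}

\section{Deformations of scalar curvature along the ends}

In this section we give one deformation for each of the three signs at an end, and then combine them. The first turns nonnegative scalar curvature into positive scalar curvature. When $R_g\geq0$ and $R_g\not\equiv0$, the existence of a complete metric of positive scalar curvature is due to Kazdan (\cite{Kazdan1}). Our proof uses the boundary layer from \cite{B-M-N, Yuan}.

\begin{lemma}\label{lem:spread}
Let $g$ be complete and let $B\subset M$ be a small closed ball. There is a complete metric $g'$ with $R_{g'}>R_g$ at all points outside $B$ where $R_g\geq0$. If $R_g>0$ on $B$, we can also arrange that $R_{g'}>0$ on $B$.
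\end{lemma}

\begin{proof}
Exhaust $M$ by increasing connected relatively compact smooth domains $\Omega_k\supset B$. Choose a smooth function $V$ supported in $B$, so negative that the first Dirichlet eigenvalue of $-\Delta_g+V$ on $\Omega_1$ is negative. Then it is negative on every $\Omega_k$. Let $0<\phi_k\leq\frac12$ be a first eigenfunction on $\Omega_k$. On $\Omega_k\setminus B$ we have $\Delta_g\phi_k>0$, and so
$$\Delta_ge^{-1/\phi_k}=e^{-1/\phi_k}\left(\frac{\Delta_g\phi_k}{\phi_k^2}+\frac{(1-2\phi_k)|\nabla\phi_k|^2}{\phi_k^4}\right)>0.$$
The function $e^{-1/\phi_k}$ extends smoothly by zero. For rapidly decreasing $\varepsilon_k>0$, the sum $\psi=\sum_k\varepsilon_ke^{-1/\phi_k}$ is smooth, takes values in $[0,1]$, and has $\Delta_g\psi>0$ outside $B$.

Put $u=1-t\psi$ with $0<t\leq\frac12$. The metric $g'=u^{\frac4{n-2}}g$ is complete, and
$$R_{g'}=u^{1-p}R_g+atu^{-p}\Delta_g\psi.$$
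This gives the first assertion. The second follows by taking $t$ small.
\end{proof}

We turn to uniformly positive ends. A \emph{band} is a compact Riemannian $n$-manifold $X$, possibly disconnected, whose boundary components are divided into two groups $\partial_-X$ and $\partial_+X$. Its \emph{width} is the infimum of the lengths of curves from $\partial_-X$ to $\partial_+X$.

For a function $f$ on $(X,g)$, let $\bar g=g+df^2$ be the metric of its graph in $X\times\mathbb{R}$. Quantities defined by $\bar g$ carry a bar. Put
$$W=\sqrt{1+|\nabla f|^2},\qquad\Theta=W^{-1},\qquad H=H[f]=\dv_g(\Theta\nabla f).$$
Let $\nu$ be the upward unit normal and $\mathrm{II}$ the second fundamental form of the graph, and let $\Ric$ be the Ricci tensor of $X\times\mathbb{R}$. We have $|\bar\nabla f|\leq1$ and $\bar\Delta f=\Theta H$. The Gauss equation and the Jacobi equation for vertical translations read
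\begin{align}
\bar R&=R_g-2\Ric(\nu,\nu)+H^2-|\mathrm{II}|^2,\label{eq:gauss}\\
-\Theta^{-1}\bar\Delta\Theta&=|\mathrm{II}|^2+\Ric(\nu,\nu)+\Theta\langle\nabla H,\nabla f\rangle_g.\label{eq:jacobi}
\end{align}
Consequently
\begin{equation}\label{eq:SY}
\bar R-2\Theta^{-1}\bar\Delta\Theta\geq R_g+H^2+2\Theta\langle\nabla H,\nabla f\rangle_g.
\end{equation}

\begin{lemma}\label{lem:graph}
Let $(X,g)$ be a band with $R_g\geq1$ and width at least $30$. There are a constant $C$ and neighborhoods $V_\pm$ of $\partial_\pm X$ with the following property. For every $L\geq10$ there is a smooth function $f:X\to[0,L]$, equal to $0$ on $V_-$ and to $L$ on $V_+$, such that
\begin{equation}\label{eq:graph}
|H|\leq C\quad\text{and}\quad-2\bar\Delta\Theta+\bar R\Theta\geq\tfrac12\Theta.
\end{equation}
\end{lemma}

\begin{proof}
Since $30>8\pi$, there is a smooth function $\eta:X\to[-\pi,\pi]$ with $|\nabla\eta|\leq\frac14$ and $\eta=\pm\pi$ near $\partial_\pm X$. Extend $g$ smoothly to the double $\hat X$ of $X$, and extend $\eta$ by reflection.

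Let $d$ be the signed distance to $\partial X$ in $\hat X$. Choose $d_0>0$ so that $d$ is smooth and $\eta$ is locally constant near $\{|d|\leq d_0\}$. On $\{|d|<d_0\}$ fix a smooth function $\beta=\beta(d)\geq0$ which vanishes for $|d|\leq d_0/2$ and equals $(d_0-|d|)^{-1}$ for $|d|$ near $d_0$. Then
$$H[\beta]=\frac{\beta''}{(1+\beta'^2)^{3/2}}+\frac{\beta'\Delta d}{(1+\beta'^2)^{1/2}}$$
is bounded above by a constant $\kappa>0$. Choose a smooth odd function $h$ on $\mathbb{R}$ with
$$1\leq h'\leq1+h^2,\qquad h(\pi/2)>\kappa.$$
For this it is enough to follow the tangent function until it reaches $\kappa$, and to cut off the term $h^2$ in $h'=1+h^2$ afterwards.

For $0<\varepsilon\leq1$, let $\tau$ be a smooth function on $\mathbb{R}$ with $\tau'>0$ and
$$\tau(t)=-\pi+\frac t\varepsilon\ \text{ for }t\leq2\varepsilon,\qquad\tau(t)=\pi+\frac{t-L}\varepsilon\ \text{ for }t\geq L-2\varepsilon.$$
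We will solve
\begin{equation}\label{eq:pmc}
H[f]=h(\tau(f)-\eta)\quad\text{on }\hat X.
\end{equation}
Below, $C$ denotes constants independent of $\varepsilon$ and $L$.

\emph{Existence.} At a maximum point of a solution we have $\tau(f)\leq\eta$, and at a minimum point $\tau(f)\geq\eta$. Hence $0\leq f\leq L$ and $|H|\leq h(2\pi)$. Moreover
\begin{equation}\label{eq:dH}
\Theta\langle\nabla H,\nabla f\rangle\geq h'\cdot\big(\tau'(f)(W-1)-|\nabla\eta|\big),
\end{equation}
because $\Theta|\nabla f|^2\geq W-1$. Since $\bar\Delta\log W\geq-\Theta^{-1}\bar\Delta\Theta$, equation \eqref{eq:jacobi} gives
\begin{equation}\label{eq:W}
\bar\Delta\log W\geq\tau'(f)(W-1)-C.
\end{equation}
At a maximum point of $W$ this bounds $W$ in terms of $\min_{[0,L]}\tau'$. Estimates of all orders follow from the H\"older estimate for the gradient and Schauder theory (\cite[Chapters 6 and 13]{G-T}).

The same estimates hold when $\eta$ is replaced by $s\eta$ with $0\leq s\leq1$. For $s=0$ there is a constant solution. The linearized operator is invertible, as its zeroth order coefficient is $-h'\tau'<0$. So the continuity method gives a smooth solution of \eqref{eq:pmc}.

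\emph{Estimates near the boundary.} Consider the part of $\{|d|<d_0\}$ around $\partial_-X$, where $\eta=-\pi$. There $f-\beta$ attains a maximum, and at a maximum point $H[f]\leq H[\beta]\leq\kappa$. At that point $\tau(f)<-\pi/2$, that is, $f<\pi\varepsilon/2$. It follows that on $\{|d|\leq d_0/2\}$,
$$0\leq f\leq\pi\varepsilon/2,\qquad H[f]=h(f/\varepsilon).$$

This barrier argument is due to Concus and Finn (\cite{C-F}), and it can be iterated. Suppose that $f\leq m\leq2$ on a closed collar inside $\{|d|\leq d_0/2\}$. Fix a smooth function $\beta_1\geq0$ which equals $1$ on the boundary of this collar and vanishes on a smaller collar. At a positive maximum of $f-m\beta_1$ we have $f/\varepsilon\leq h(f/\varepsilon)\leq Cm$. So $f\leq C\varepsilon m$ on the smaller collar. Applying this twice, for small $\varepsilon$, we get $0\leq f\leq C\varepsilon^3$ and $|H|\leq C\varepsilon^2$ on a fixed collar.

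Let $\zeta$ be a cutoff function supported in this collar. Then $|\bar\nabla\zeta|\leq C$, and
$$\bar\Delta\zeta=\bar g^{ij}\nabla_i\nabla_j\zeta-\Theta H\langle\nabla f,\nabla\zeta\rangle$$
is bounded by $C$. Here $\tau'(f)=1/\varepsilon\geq1$, so \eqref{eq:W} at a maximum point of $\zeta^2W$ gives $\zeta^2W\leq C$. On successively smaller collars we now obtain a uniform $C^{1,\alpha}$ bound for $f$; then $\|f\|_{C^{1,\alpha}}\leq C\varepsilon^2$ by the $W^{2,q}$ estimate; then $\|H\|_{C^{1,\alpha}}\leq C\varepsilon$ by the equation; and finally
$$\|f\|_{C^3}\leq C\varepsilon$$
by Schauder estimates. The same argument applies to $L-f$ near $\partial_+X$.

\emph{Cutting off.} In the last collars, multiply $f$ (near $\partial_-X$) and $L-f$ (near $\partial_+X$) by fixed cutoff functions vanishing near $\partial X$. Call the resulting function on $X$ again $f$. On these collars its first three derivatives are bounded by $C\varepsilon$. So for a small $\varepsilon$ independent of $L$, the right side of \eqref{eq:SY} is at least $\frac12$ there, and $|H|\leq1$. Elsewhere in $X$, \eqref{eq:pmc} and \eqref{eq:dH} show that the right side of \eqref{eq:SY} is at least
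$$1+h^2-2h'|\nabla\eta|\geq\tfrac12(1+h^2)\geq\tfrac12.$$
This proves \eqref{eq:graph}.
\end{proof}

Inequality \eqref{eq:graph} bounds a first Dirichlet eigenvalue from below, uniformly in $L$. We now turn it into a pointwise bound. The difficulty is that the natural conformal factor, a power of $\Theta$, is very small where the graph is steep, so it could undo the stretching.

\begin{proposition}\label{prop:neck}
Let $(X,g)$ be a band with $R_g\geq1$ and width at least $30$. For every $\ell>0$ there is a metric $\tilde g$ on $X$, of width at least $\ell$, with
$$R_{\tilde g}\geq2^{-7},\qquad\tilde g=g\ \text{ near }\partial_-X,\qquad\tilde g=\tfrac14g\ \text{ near }\partial_+X.$$
\end{proposition}

\begin{proof}
Take $f$ from Lemma \ref{lem:graph} with $L$ large, and put $P=-a\bar\Delta+\bar R$. Integrals and norms refer to $\bar g$ unless indicated, and $C,c>0$ denote constants independent of $L$.

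\emph{Uniform estimates.} By \eqref{eq:gauss}, $\bar R\leq C_0$ for a constant $C_0\geq1$ independent of $L$. Since $W=\Theta+\Theta|\nabla f|^2$, integration by parts gives
\begin{equation}\label{eq:vol}
\Vol(X,\bar g)\leq\Vol(X,g)-\int_XfH\,dv_g\leq CL.
\end{equation}
Let $v$ vanish on $\partial X$. Multiplying the second inequality in \eqref{eq:graph} by $v^2/\Theta$ and integrating, we obtain
\begin{equation}\label{eq:eigen}
\int_X\big(2|\bar\nabla v|^2+\bar Rv^2\big)\geq\frac12\int_Xv^2.
\end{equation}
As $a>2$, the first Dirichlet eigenvalue of $P$ is positive. So the Dirichlet problem for $P$ is solvable and the comparison principle holds.

Embed $(X,g)$ isometrically in a Euclidean space $\mathbb{R}^N$. The graph of $f$ becomes a submanifold of $\mathbb{R}^{N+1}$ whose mean curvature vector is bounded independently of $L$. The Michael--Simon inequality (\cite{M-S}) therefore gives
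\begin{equation}\label{eq:sob}
\|v\|^2_{L^{2n/(n-2)}}\leq C\int_X\big(|\bar\nabla v|^2+v^2\big).
\end{equation}

\emph{A supersolution with the right boundary values.} Put
$$\theta=\log\Theta,\qquad\varphi=-\frac{(n-2)\log2}{2L}\,f,\qquad u_1=\exp\Big(\frac2a\theta+\varphi\Big).$$
Then $0<u_1\leq1$, and $u_1^{\frac4{n-2}}$ equals $1$ on $V_-$ and $\frac14$ on $V_+$. By \eqref{eq:graph} we have $\bar R-2\bar\Delta\theta\geq\frac12+2|\bar\nabla\theta|^2$, and also $|\bar\nabla\varphi|+|\bar\Delta\varphi|\leq C/L$. Since $a>4$, for large $L$ we get
\begin{equation}\label{eq:u1}
\frac{Pu_1}{u_1}\geq\frac12+\Big(2-\frac8a\Big)|\bar\nabla\theta|^2-a\bar\Delta\varphi-2a|\bar\nabla\varphi|^2\geq\frac14.
\end{equation}

\emph{A correction which keeps the band wide.} Let $\sigma=L^{-1/3}$. We solve
\begin{equation}\label{eq:z}
Pz=\sigma+z^p\ \text{ in }X,\qquad z=0\ \text{ on }\partial X.
\end{equation}
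Put $z_0=0$, and let $z_{k+1}$ solve $Pz_{k+1}=\sigma+z_k^p$ with zero boundary values. By the comparison principle the sequence is increasing. For $y\geq0$ vanishing on $\partial X$, define
$$\mathcal{N}(y)^4=\int_X\Big(|\bar\nabla(y^2)|^2+\tfrac12y^4\Big).$$
Since $3a/4>3$, inequality \eqref{eq:eigen} with $v=y^2$ gives
$$\int_Xy^3Py=\int_X\Big(\frac{3a}4|\bar\nabla(y^2)|^2+\bar Ry^4\Big)\geq\mathcal{N}(y)^4.$$
By \eqref{eq:sob} and interpolation, $\|y\|_{L^r}\leq C\mathcal{N}(y)$ for $4\leq r\leq\frac{4n}{n-2}$. This range contains $p+3$. H\"older's inequality now yields
$$\mathcal{N}(z_{k+1})^4\leq\sigma\Vol(X,\bar g)^{1/4}\|z_{k+1}\|_{L^4}^3+\|z_k\|_{L^{p+3}}^p\|z_{k+1}\|_{L^{p+3}}^3.$$
Using \eqref{eq:vol}, we find
$$\mathcal{N}(z_{k+1})\leq C_1\big(L^{-1/12}+\mathcal{N}(z_k)^p\big)$$
with $C_1$ independent of $L$. As $p>1$, for large $L$ it follows by induction that $\mathcal{N}(z_k)\leq2C_1L^{-1/12}$ for all $k$.

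In particular $z_k^{p-1}$ is bounded in $L^n$, because $n(p-1)=\frac{4n}{n-2}$. Also $Pz_k\leq\sigma+z_k^{p-1}z_k$. Since $n>n/2$, Moser iteration (\cite[Chapter 8]{G-T}) bounds $z_k$ uniformly in $k$, for each fixed $L$. Thus $z_k$ increases to a solution $z$ of \eqref{eq:z}, smooth and positive in the interior.

On $V_-\cup V_+$ we have $\bar g=g$, so local elliptic estimates there do not depend on $L$. Since $\|z\|_{L^{4n/(n-2)}}\to0$ and $\sigma\to0$, they show that
\begin{equation}\label{eq:small}
z\to0\ \text{ in $C^1$ on compact subsets of the interior of $V_-\cup V_+$, as }L\to\infty.
\end{equation}

For a lower bound, note that $(-a\bar\Delta+C_0)z\geq\sigma$. The function $\sin(\pi f/L)$ vanishes on $\partial X$, and $|\bar\Delta\sin(\pi f/L)|\leq C$. By the maximum principle,
\begin{equation}\label{eq:lower}
z\geq c\,\sigma\sin(\pi f/L).
\end{equation}

\emph{The metric.} Fix a cutoff $0\leq\chi\leq1$ which vanishes near $\partial X$, with $1-\chi$ supported in $V_-\cup V_+$. Put
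$$u=u_1+\chi z,\qquad\tilde g=u^{\frac4{n-2}}\bar g.$$
Then $\tilde g$ has the required form near $\partial_\pm X$. On $\supp\nabla\chi$ we have $u_1\geq2^{-(n-2)/2}$, so by \eqref{eq:small} the terms containing derivatives of $\chi$ are bounded by $u_1/8$ for large $L$. By \eqref{eq:u1} and \eqref{eq:z}, and since $u_1\leq1$ and $p\leq5$,
$$Pu\geq\tfrac18u_1+\chi z^p\geq\tfrac18\big(u_1^p+(\chi z)^p\big)\geq2^{-p-2}u^p\geq2^{-7}u^p.$$
Thus $R_{\tilde g}\geq2^{-7}$.

Finally, $\chi=1$ wherever $0<f<L$, and $|\bar\nabla f|\leq1$. By \eqref{eq:lower}, every curve from $\partial_-X$ to $\partial_+X$ has $\tilde g$-length at least
$$\int_0^L\big(c\,\sigma\sin(\pi t/L)\big)^{\frac2{n-2}}\,dt\geq c'L\sigma^2=c'L^{1/3}$$
for a constant $c'>0$ independent of $L$. This exceeds $\ell$ for large $L$.
\end{proof}

Call an unbounded component of some $M\setminus A_k$, $k\geq1$, an \emph{outer region}. Two outer regions are either nested or have disjoint closures, and each compact set meets only finitely many of them. So the maximal members of any family of outer regions have disjoint closures, form a locally finite family, and contain every member.

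\begin{proposition}\label{prop:growth}
Let $g$ be complete. There is a complete metric $g'$ with the following properties: $R_{g'}>0$ wherever $R_g>0$, and $R_{g'}\to+\infty$ at every end $e$ with $\liminf_eR_g>0$.
\end{proposition}

\begin{proof}
Let $E$ be a maximal outer region with $\lambda=\inf_ER_g>0$. The metric $\lambda g$ has scalar curvature at least $1$ on $E$. Let $\rho\geq0$ be a smooth proper function on $M$ with $|\nabla\rho|_{\lambda g}\leq1$. Choose regular values $t_1<t_2<\cdots$ of $\rho$ with $t_{j+1}-t_j\geq30$, where $t_1$ exceeds the maximum of $\rho$ on the closed $1$-neighborhood of $\partial E$ with respect to $g$.

Apply Proposition \ref{prop:neck} to $\lambda g$ on the bands
$$X_j=E\cap\{t_j\leq\rho\leq t_{j+1}\},$$
with $\ell=2^j$, to obtain metrics $\tilde g_j$. Put $g'=\lambda^{-1}4^{1-j}\tilde g_j$ on $X_j$, and $g'=g$ on the rest of $E$. These pieces fit together smoothly. On $X_j$ the scalar curvature is at least $2^{-7}4^{j-1}\lambda$, and the width is at least $2\lambda^{-1/2}$.

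Do this in every such region $E$, and leave $g$ unchanged elsewhere. The assertions on $R_{g'}$ are then clear. To check completeness, consider a divergent curve. If it eventually stays in one region $E$, it crosses infinitely many of the bands $X_j$ of that region. If it eventually avoids all the bands, its length is eventually measured by $g$. In the remaining case it passes infinitely often between a band and the boundary of a region, and each passage has length at least $1$. In all cases its length is infinite.
\end{proof}

The last deformation makes the negative part of the scalar curvature decay.

\begin{lemma}\label{lem:negative}
Let $g$ be complete. There is a complete metric $g'$ with $\liminf_{x\to\infty}R_{g'}(x)\geq0$, which is a constant multiple of $g$ on each outer region where $R_g>0$.
\end{lemma}

\begin{proof}
Let $F_j$ be the maximal outer regions on which $R_g>0$, and put $Y=M\setminus\bigcup_jF_j$. For each $k$, let $Y_k$ be the union of $A_k$ with the finitely many $\overline F_j$ that meet it. The set $Y_k\cap Y$ is compact. Hence there is a smooth function $0\leq\zeta_k\leq1$ which equals $1$ on $Y_k$, vanishes on the remaining $F_j$, and whose support meets $Y$ in a compact set.

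Choose $0<\varepsilon_k\leq2^{-k}$ with
$$\varepsilon_k(1+|R_g|)\big(\zeta_k+|\nabla\zeta_k|+|\Delta_g\zeta_k|\big)\leq2^{-k}\quad\text{on }Y,$$
and put $w=\sum_k\varepsilon_k\zeta_k$. Since $\zeta_k=1$ on $A_k$, the function $w$ is smooth and $0<w\leq1$. It is constant on each $F_j$. The metric $g'=w^{-2}g$ is complete, and
$$R_{g'}=w^2R_g+2(n-1)w\Delta_gw-n(n-1)|\nabla w|^2.$$
This is positive on each $F_j$ and tends to zero at infinity in $Y$.
\end{proof}

We are now ready for the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $K=R_g$ for a complete metric $g$, then $s_K=s_{R_g}$. Conversely, let $g$ be complete with $s_K\leq s_{R_g}$. If $K$ and $R_g$ both vanish identically, there is nothing to prove. Otherwise, either $K$ is negative somewhere, or $K\geq0$ and $s_{R_g}(M)=1$.

Apply Lemma \ref{lem:spread}, taking $B\subset\{R_g>0\}$ in the second case, and then apply Proposition \ref{prop:growth}. We obtain a complete metric, still called $g$, such that:
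\begin{itemize}
\item[(a)] $R_g>0$ near every end with $s_K(e)\geq0$;
\item[(b)] $R_g\to+\infty$ at every end with $s_K(e)=1$;
\item[(c)] $R_g>0$ on $M$, if $K\geq0$.
\end{itemize}
If $K$ is negative somewhere, apply Lemma \ref{lem:negative} as well. This preserves (a) and (b). In both cases we then have
\begin{itemize}
\item[(d)] $\liminf_{x\to\infty}R_g(x)\geq0$.
\end{itemize}

These four properties are unchanged by scaling, and a scaling gives condition $(i)$ of Proposition \ref{prop:criterion}. Indeed, if $\inf_MK<0$, then $R_g$ is bounded below by (d), and we multiply $g$ by a large constant. If $\inf_MK=0$, then $(i)$ is (c). If $\inf_MK>0$, then $R_g$ has a positive minimum by (b) and (c), and we multiply $g$ by a small constant.

To check condition $(ii)$, fix an end $e$ and an index $k$, and put $m=\inf_{U_k(e)}K$. If $s_K(e)=-1$, then $m<0$, and $R_g>m$ near $e$ by (d). If $s_K(e)=0$, then $m\leq0$, and we use (a). If $s_K(e)=1$, then $m<+\infty$, and we use (b). So Proposition \ref{prop:criterion} applies, and $K$ is the scalar curvature of a complete metric.
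\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:three}]
In $(I)$ all entries of $s_K$ equal $-1$, so we may take any complete metric $g$ in Theorem \ref{thm:main}. If $R_g>0$, then $s_{R_g}(M)=1$ and $s_{R_g}(e)\geq0$ at all ends. If $\inf_MR_g>0$, then all entries of $s_{R_g}$ equal $1$. This proves the direct implications in $(II)$ and $(III)$. For the converses, prescribe a positive function tending to zero at infinity in $(II)$, and the constant $1$ in $(III)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
A half-cylinder over a round sphere, smoothly capped off, gives a complete metric of uniformly positive scalar curvature on $\mathbb{R}^n$. This proves $(I)$. The product of a flat torus with a paraboloid has positive scalar curvature, which gives sufficiency in $(II)$. The flat metric gives sufficiency in $(III)$.

For necessity we use two known results. First, a metric on $T^{n-1}\times[0,1]$ with scalar curvature at least $\lambda>0$ has width at most $C(n)/\sqrt\lambda$ (\cite{Gromov1}; see \cite{Cecchini, Zeidler} for all dimensions). In $(II)$ and $(III)$ every neighborhood of an end contains such bands of arbitrarily large width for any complete metric. Hence $\liminf_eK\leq0$ at every end. Second, $T^{n-1}\times\mathbb{R}$ has no complete metric of positive scalar curvature (\cite{G-L}). By Lemma \ref{lem:spread}, it therefore has no complete metric with $R_g\geq0$ and $R_g\not\equiv0$.
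\end{proof}

\end{document}
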